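\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem{prob}[thm]{Problem}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\w}{{\rm w}}
\newcommand{\lab}{\operatorname{lab}}

\begin{document}

\title[Rosenthal's dichotomy and Sidon sets]{The range of Rosenthal's dichotomy for locally compact groups, and a group without infinite Sidon sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ferrer, Hern\'andez and T\'arrega proved that every sequence in a metrizable locally compact group has a weak Cauchy subsequence or contains an infinite $I_0$ set. We show that a locally compact group satisfies this dichotomy if and only if its character is smaller than the splitting number. We then show that the second alternative can be entirely absent from an infinite discrete group. For that purpose, we construct an infinite, finitely generated, simple group with the Howe--Moore property. Its weak and Eberlein compactifications are both the one-point compactification, so it contains no infinite $I_0$ set and no infinite weak Sidon set. This answers in the negative a question of Fig\`a-Talamanca from 1977 and a problem of Ferrer, Hern\'andez and T\'arrega.
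\end{abstract}

\subjclass[2020]{Primary 22D05, 43A46; Secondary 22D10, 20F67, 03E17}
\keywords{Locally compact group; $I_0$ set; Sidon set; Weak compactification; Splitting number; Howe--Moore property; Dehn filling}

\maketitle

\section{Introduction}

By Rosenthal's theorem \cite{Ros}, the unit vector basis of $\ell_1$ is the only obstruction to extracting a weak Cauchy subsequence from a bounded sequence in a Banach space. This paper deals with two questions about the analogue of this theorem for locally compact groups: which groups satisfy it, and whether the obstruction occurs in every infinite discrete group. We begin with the definitions.

Let $G$ be a locally compact group. We write $B(G)$ for the algebra of matrix coefficients of its continuous unitary representations. A positive definite function is \emph{pure} if it is a diagonal coefficient of an irreducible representation. The \emph{weak compactification} $\w G$ and the \emph{Eberlein compactification} $eG$ are the spectra of the unital $C^*$-algebras of functions generated by the pure positive definite functions and by $B(G)$, respectively. A sequence $\{g_n\}_{n<\omega}$ is \emph{weak Cauchy} if $\{\varphi(g_n)\}_{n<\omega}$ converges for every pure $\varphi$. A set $E\subseteq G$ is an \emph{$I_0$ set} (resp.\ a \emph{weak Sidon set}) if every bounded function on $E$ extends continuously to $\w G$ (resp.\ to $eG$). Thus $I_0$ sets are weak Sidon sets.

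For abelian groups, $\w G$ is the Bohr compactification, and $I_0$ sets go back to Hartman and Ryll-Nardzewski \cite{HR}. In the discrete case they are found everywhere.

\begin{thm}[van Douwen \cite{vD90}]
Every infinite subset of a discrete abelian group contains an infinite $I_0$ set.
\end{thm}

Without commutativity, one has the following dichotomy.

\begin{thm}[Ferrer, Hern\'andez and T\'arrega \cite{FHT}]\label{FHT}
In a metrizable locally compact group, a sequence with no weak Cauchy subsequence contains an infinite $I_0$ set.
\end{thm}

It is observed in \cite{FHT} that, consistently with ZFC, the dichotomy fails for some compact group; see \cite{FH} for later work on $\w G$. The exact threshold turns out to be the \emph{splitting number} $\mathfrak s$. This is the least cardinal $\kappa$ for which $\{0,1\}^\kappa$, or equivalently $[0,1]^\kappa$, is not sequentially compact, and $\omega_1\le\mathfrak s\le\mathfrak c$ (see \cite{vD84}). The same cardinal is known to govern sequential compactness of compact groups (see \cite{Rez}).

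Theorem \ref{FHT} does not say whether infinite interpolation sets exist. Fig\`a-Talamanca \cite[p.~57]{FT} asked whether every infinite discrete group contains an infinite weak Sidon set (see also \cite{LR}), and the corresponding problem for $I_0$ sets is posed in \cite{FHT}. Positive results were obtained for $FC$-groups in \cite{DS}, and under further sufficient conditions in \cite{FHT}.

Among non-discrete groups there is a classical obstruction. A group has the \emph{Howe--Moore property} if the coefficients of its unitary representations without non-zero invariant vectors vanish at infinity. Connected simple Lie groups with finite centre have this property \cite{HM}. We refer to \cite{CCLTV} for a general study and to \cite{CT} for recent totally disconnected examples. To our knowledge, no infinite discrete example was known. We construct one here.

The paper is organized in the following way. Section 2 determines the groups that satisfy the dichotomy, and is independent of the rest. Section 3 contains the tools from hyperbolic groups, mainly the Dehn filling of Osin \cite{Osin} and Groves and Manning \cite{GM08}. In Section 4 we label Ramanujan graphs at random in order to force a spectral gap for prescribed averages. This idea, including the comparison of walks on the graph with walks on the group, is due to Gromov \cite{Gro}; see also \cite{Sil,AD}. The main additional point is that the averages not yet treated can be kept free, so that they can be treated later. In Section 5 we pass to a limit of hyperbolic quotients, in the manner of Ol'shanskii \cite{Ols}.

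Our main results are the following. Here $\chi(G)$ is the least cardinality of a neighbourhood base at the identity, so that metrizability means $\chi(G)\le\omega$.

\begin{thmx}\label{A}
For a locally compact group $G$, the following are equivalent:
\begin{enumerate}[(a)]
\item $\chi(G)<\mathfrak s$.
\item Every sequence in $G$ has a subsequence along which all functions of $B(G)$ converge, or contains an infinite $I_0$ set.
\item Every sequence in $G$ has a weak Cauchy subsequence or contains an infinite $I_0$ set.
\item Every sequence in $G$ has a weak Cauchy subsequence or contains an infinite weak Sidon set.
\end{enumerate}
\end{thmx}

The averages in the next theorem are those used by Powers \cite{Pow} for the regular representation of a free group.

\begin{thmx}\label{B}
There are constants $C,\alpha>0$ such that every non-cyclic torsion-free hyperbolic group has an infinite quotient $G$ with the following property. For each non-empty finite set $F\subseteq G$, all but finitely many $g\in G$ satisfy
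\begin{equation}\label{powers}
\sup_\pi\Big\|\frac1{|F|}\sum_{a\in F}\pi(aga^{-1})\Big\|\le C|F|^{-\alpha},
\end{equation}
where $\pi$ ranges over the unitary representations of $G$ without non-zero invariant vectors.
\end{thmx}

\begin{thmx}\label{C}
There is an infinite, two-generated, simple, discrete group $G$ with the Howe--Moore property. Both $\w G$ and $eG$ are the one-point compactification of $G$. Hence every sequence of distinct elements of $G$ is weak Cauchy, and $G$ contains no infinite weak Sidon set and no infinite $I_0$ set.
\end{thmx}

\section{The dichotomy beyond metrizable groups}

The first lemma shows that, in passing from a quotient to a compact extension, only finitely many new functions have to be controlled for each irreducible representation of the kernel. A related use of $\pi\otimes\overline\pi$ appears in \cite{CT}.

\begin{lem}\label{extension}
Let $K$ be a compact normal subgroup of a locally compact group $H$, and let $\{g_n\}_{n<\omega}\subseteq H$ be such that every function of $B(H/K)$ converges along $\{g_nK\}_{n<\omega}$. There is $\Phi\subseteq B(H)$ with $|\Phi|\le\omega\cdot|\widehat K|$ such that, whenever all functions of $\Phi$ converge along a subsequence, so do all functions of $B(H)$.
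\end{lem}

\begin{proof}
For $\tau\in\widehat K$ acting on $\C^d$, let $V_\tau$ be the space of maps $f\colon H\to\C^d$ with coordinates in $B(H)$ such that $f(gk)=\tau(k)^{-1}f(g)$ for $g\in H$ and $k\in K$. If $f,f'\in V_\tau$, then $g\mapsto\langle f(g),f'(g)\rangle$ belongs to $B(H)$ and is constant on the cosets of $K$, so it comes from $B(H/K)$. Hence
$$[f,f']=\lim_n\,\langle f(g_n),f'(g_n)\rangle$$
is a positive semidefinite form on $V_\tau$. The Gram matrix of any $d+1$ elements is a limit of singular matrices. Therefore the null space $\{f:f(g_n)\to0\}$ has codimension at most $d$. Choose a basis of a complement, and let $\Phi$ consist of the coordinates of these maps for all $\tau$.

If the functions of $\Phi$ converge along a subsequence, so do all members of all the spaces $V_\tau$. Their coordinates span a uniformly dense subspace of $B(H)$, because every unitary representation of $K$ is a direct sum of irreducible ones.
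\end{proof}

The recursion in the next proof is due to Haydon \cite{Hay}.

\begin{lem}\label{cube}
There is a sequence $\{x_n\}_{n<\omega}$ in $\{0,1\}^{\mathfrak s}$ without convergent subsequences such that every infinite $M\subseteq\omega$ has a subset that is not of the form $\{n\in M:x_n\in O\}$ with $O$ clopen.
\end{lem}

\begin{proof}
The cube has $\mathfrak s$ clopen sets. Thus, if $\mathfrak s<\mathfrak c$, any sequence without convergent subsequences will do.

Suppose that $\mathfrak s=\mathfrak c$, and list the infinite subsets of $\omega$ as $\{M_\xi\}_{\xi<\mathfrak c}$. We construct increasing algebras $\mathcal B_\xi$ of subsets of $\omega$, with $|\mathcal B_\xi|\le|\xi|+\omega$, and sets $N_\xi\subseteq M_\xi$ such that $N_\beta\ne B\cap M_\beta$ for all $\beta\le\xi$ and $B\in\mathcal B_\xi$. Start with the finite and cofinite sets, and take unions at limit stages. Given $\mathcal B_\xi$, the set $N_\xi$ exists by cardinality. The sets $N_\beta\triangle(B\cap M_\beta)$, for $\beta\le\xi$ and $B\in\mathcal B_\xi$, are infinite and fewer than $\mathfrak c$. So, in an almost disjoint family of $\mathfrak c$ infinite subsets of $M_\xi$, some member $X_\xi$ contains none of them. Let $\mathcal B_{\xi+1}$ be generated by $\mathcal B_\xi$ and $X_\xi$. Each of its members agrees outside $X_\xi$ with a member of $\mathcal B_\xi$, so the requirement is preserved.

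Put $\mathcal B=\bigcup_\xi\mathcal B_\xi$ and $x_n=(1_B(n))_{B\in\mathcal B}$. Since $X_\xi$ and $M_\xi\setminus X_\xi$ are infinite, no subsequence converges. In particular $|\mathcal B|=\mathfrak s$. Finally, $\{n:x_n\in O\}\in\mathcal B$ for each clopen $O$, so $N_\xi$ is the required subset of $M_\xi$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{A}}]
Every sequence in $G$ lies in an open $\sigma$-compact subgroup $H$. By the Kakutani--Kodaira theorem, $H$ has a compact normal subgroup $K$ with $H/K$ second countable. As $K$ is a $G_\delta$ set, the cardinals $\chi(G)$, $|\widehat K|$ and the weight of $K$ agree after multiplication by $\omega$.

$(a)\Rightarrow(b)$. Apply Theorem \ref{FHT} to $\{g_nK\}_{n<\omega}$. Pure positive definite functions lift from $H/K$ to $H$, and they extend to pure functions on $G$ because $H$ is open \cite[proof of Lemma 3.2]{Bic}. Thus an infinite $I_0$ set in $\{g_nK\}_{n<\omega}$ gives one in $\{g_n\}_{n<\omega}$.

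Otherwise, we may assume that $\{g_nK\}_{n<\omega}$ is weak Cauchy. On a second countable group, each continuous positive definite function is an integral of pure ones. So, by dominated convergence as in \cite{FHT}, every function of $B(H/K)$ converges along the sequence. The family $\Phi$ of Lemma \ref{extension} has cardinality less than $\mathfrak s$. Hence its members converge along a common subsequence, and (b) follows.

$(b)\Rightarrow(c)\Rightarrow(d)$ is clear.

$(d)\Rightarrow(a)$. An infinite compact group of weight $\kappa$ contains a homeomorphic copy of $\{0,1\}^\kappa$ (see \cite{Sha}). So if $\chi(G)\ge\mathfrak s$, then $K$ contains a copy of $\{0,1\}^{\mathfrak s}$. Take in it the sequence of Lemma \ref{cube}. Pure functions separate points, so a weak Cauchy subsequence would have a single cluster point and would converge. If $E$ were an infinite weak Sidon subset of the sequence, then complementary subsets of $E$ would have disjoint closures in the cube, and would be separated by a clopen set. Both possibilities contradict Lemma \ref{cube}.
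\end{proof}

\section{Hyperbolic groups and their fillings}

From now on all groups are discrete. A finitely generated group comes with a finite symmetric generating set $S$ and the word length $|\cdot|$, and its quotients carry the image of $S$. A subgroup is \emph{undistorted} if it is finitely generated and quasi-isometrically embedded. We write $(x|y)_o$ for the Gromov product. In a $\delta$-hyperbolic graph, we take $\delta$ to serve both for slim triangles and for the four point inequality. See \cite{BH,GH} for the standard facts.

\begin{defn}
Let $\mathcal C$ be the class of non-elementary hyperbolic groups that have no element of order two and in which every non-trivial element of finite order has finite centralizer. A finite subset $A$ of a group is \emph{admissible} if all elements of $A^{-1}A$ have finite order. A family $\{P_i\}$ of subgroups is \emph{malnormal} if $P_i\cap yP_jy^{-1}\ne\{1\}$ implies $i=j$ and $y\in P_i$.
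\end{defn}

Let $Q\in\mathcal C$. An infinite virtually cyclic subgroup of $Q$ has no non-trivial finite normal subgroup and is not dihedral, so it is cyclic. Consequently, pairwise non-conjugate maximal infinite cyclic subgroups of $Q$ form a malnormal family of undistorted subgroups.

\subsection{Leinert pairs}

We use the following form of the local-to-global principle and the stability of quasi-geodesics \cite[Chapter 5]{GH}.

\begin{fact}\label{chain}
Given $\delta$ and $K$, there are $D$ and $K'$ with the following property. Let $(z_i)_{i\in\Z}$ be vertices of a locally finite $\delta$-hyperbolic graph with $(z_{i-1}|z_{i+1})_{z_i}\le K$ and $d(z_i,z_{i+1})\ge D$ for all $i$. Then
$$d(z_i,z_j)\ge\tfrac12\sum_{i\le r<j}d(z_r,z_{r+1})\qquad(i<j),$$
and the sequence has two distinct endpoints in the boundary. For each geodesic line $\Gamma$ from the negative to the positive endpoint, there are increasing integers $\sigma_i$ with $d(z_i,\Gamma(\sigma_i))\le K'$.
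\end{fact}

We call such a sequence a \emph{$K$-chain}.

\begin{defn}
Let $F$ be a finite subset of a group, $|F|\ge2$, and let $g$ be an element of the group. Put
$$g_a=aga^{-1},\qquad U(F)=F^{-1}F\setminus\{1\},\qquad \nu_{F,g}=\frac1{|F|}\sum_{a\in F}g_a,$$
and $H_{F,g}=\langle g_a^{-1}g_b:a,b\in F\rangle$. We call $(F,g)$ a \emph{Leinert pair} if none of the products
\begin{equation}\label{leinert}
g_{a_1}^{-1}g_{a_2}\cdots g_{a_{2m-1}}^{-1}g_{a_{2m}}\qquad(m\ge1,\ a_i\in F,\ a_i\ne a_{i+1})
\end{equation}
is trivial. An \emph{$(F,g)$-sequence} is a sequence $(z_i)_{i\in\Z}$ in the group with $z_{i+1}=z_iu_ig^{(-1)^i}$ and $u_i\in U(F)$.
\end{defn}

For a Leinert pair, the theorem of Akemann and Ostrand \cite{AO} gives
\begin{equation}\label{AO}
\|\lambda(\nu_{F,g})\|=2\sqrt{|F|-1}\,/\,|F|,
\end{equation}
where $\lambda$ is the regular representation. The product \eqref{leinert} equals
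$$a_1g^{-1}(a_1^{-1}a_2)\,g\,(a_2^{-1}a_3)\,g^{-1}\cdots(a_{2m-1}^{-1}a_{2m})\,g\,a_{2m}^{-1}.$$
By cyclic reduction, every non-trivial element of $H_{F,g}$ is conjugate to some $u_0gu_1g^{-1}\cdots u_{2m-1}g^{-1}$ with $u_i\in U(F)$. Hence it shifts some $(F,g)$-sequence forward.

\begin{lem}\label{pingpong}
Given $\delta$ and an integer $t\geq 1$, there is $D_0$ with the following property. Let a group act on a locally finite $\delta$-hyperbolic graph with base vertex $o$. Suppose that the elements of $F\cup U(F)$ move $o$ by at most $t$, and that
\begin{equation}\label{star}
d(y,uy)>3d(o,uo)+4\delta\quad\text{whenever }u\in U(F)\text{ and }d(o,y)=t.
\end{equation}
If $d(o,go)\ge D_0$, then $(z_io)$ is a $2t$-chain for every $(F,g)$-sequence, and the product \eqref{leinert} moves $o$ by at least $m$. In particular, $(F,g)$ is a Leinert pair.
\end{lem}

\begin{proof}
We claim that $(x|ux)_o<t$ for every vertex $x$ and every $u\in U(F)$. Otherwise, take $y\in[o,x]$ at distance $t$ from $o$. Then $(y|x)_o=t$ and $(ux|uy)_o\ge t-d(o,uo)$, whence $(y|uy)_o\ge t-d(o,uo)-2\delta$. This contradicts \eqref{star}.

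With $\epsilon=(-1)^i$, the Gromov product at $z_io$ is therefore
$$(g^\epsilon u_{i-1}^{-1}o\,|\,u_ig^\epsilon o)_o\le2t,$$
and the steps have length at least $D_0-t$. For large $D_0$, Fact \ref{chain} applies and shows that \eqref{leinert} moves $o$ by at least $m(D_0-t)-3t\ge m$.
\end{proof}

In the Cayley graph of $Q\in\mathcal C$, a non-trivial torsion element moves only finitely many vertices by less than a given amount, since its centralizer is finite. So, if $A$ is admissible, the hypotheses of Lemma \ref{pingpong} hold for all $F\subseteq A$ with one large $t$. In particular, for all sufficiently long $g$, the pair $(F,g)$ is a Leinert pair and $H_{F,g}$ is undistorted.

\subsection{Dehn filling}

Let $\mathcal P$ be a non-empty finite malnormal family of infinite, proper, undistorted subgroups of a hyperbolic group $Q$. Then $Q$ is hyperbolic relative to $\mathcal P$ \cite[Theorem 7.11]{Bow}. Let $X$ be the cusped space of \cite{GM08}. It is a locally finite hyperbolic graph, and $Q$ acts freely on its vertices. The group $Q$ is one orbit of vertices, the \emph{depth} of a vertex is its distance to $Q$, and there are finitely many orbits at each depth. The vertices of positive depth fall into connected components, the \emph{horoballs}, whose stabilizers are the conjugates of the members of $\mathcal P$.

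Given $N_P\lhd P$ for $P\in\mathcal P$, let $N$ be their normal closure in $Q$. The corresponding \emph{filling} is $\overline Q=Q/N$, which acts on $\overline X=N\backslash X$. A statement holds for \emph{sufficiently long} fillings if it holds whenever the groups $N_P$ avoid a suitable finite subset of $Q\setminus\{1\}$.

\begin{thm}[\cite{Osin,GM08,AGM,GM21}]\label{filling}
There is $\delta$ such that $X$ is $\delta$-hyperbolic and each of the following holds for sufficiently long fillings.
\begin{enumerate}[(a)]
\item $\overline X$ is $\delta$-hyperbolic, and $\overline Q$ is hyperbolic if all $P/N_P$ are finite.
\item A given ball of $X$ centred at $1$ is mapped isometrically onto the corresponding ball of $\overline X$.
\item A given undistorted subgroup of $Q$ that meets all conjugates of the members of $\mathcal P$ trivially is mapped injectively to $\overline Q$.
\end{enumerate}
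\end{thm}

For (a) and (b), see \cite[Theorem 1.1]{Osin} and \cite[Theorem 2.1 and Proposition 2.2]{GM21}. The subgroup in (c) is relatively quasiconvex by \cite[Theorem 1.5]{Hru} and has empty peripheral structure, so (c) is a special case of \cite[Proposition 4.6]{GM21}.

\begin{lem}\label{stay}
Suppose moreover that $Q\in\mathcal C$, that the members of $\mathcal P$ are torsion-free, and that $A\subseteq Q$ is admissible. There is a finite set $\Sigma\subseteq Q$ such that, for sufficiently long fillings with all $P/N_P$ finite of odd order:
\begin{enumerate}[(a)]
\item $(\overline F,\overline g)$ is a Leinert pair whenever $F\subseteq A$, $|F|\ge2$ and $\overline g\in\overline Q\setminus\overline\Sigma$;
\item $\overline Q\in\mathcal C$.
\end{enumerate}
\end{lem}

\begin{proof}
For every $r$, a non-trivial torsion element of $Q$ moves only finitely many vertices of $X$ by at most $r$. Indeed, it preserves no horoball, so these vertices have depth at most $r$, and its centralizer is finite.

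(a) By this observation, the hypotheses of Lemma \ref{pingpong} hold in $X$, with $o=1$, for some $t$ and all $F\subseteq A$. They involve only the ball of radius $2t$, so they hold in $\overline X$ with the same $\delta$ and $t$. Take $\Sigma=\{g\in Q:d_X(1,g)<D_0\}$.

(b) The members of $\mathcal P$ are proper and $Q$ is not virtually cyclic, so $Q$ has two independent loxodromic elements on $X$. Large powers of them generate a free group of rank two to which Theorem \ref{filling}(c) applies. Hence the hyperbolic group $\overline Q$ is non-elementary.

There are $\kappa$ and $\kappa'\ge3\kappa$, depending only on $\delta$, with the following two properties. A finite subgroup of $\overline Q$ has an orbit of vertices of diameter at most $\kappa$. An isometry that moves both ends of a geodesic by at most $\kappa$ moves all its points by at most $\kappa'$. Choose an integer $r$ such that no non-trivial torsion element of $Q$ moves both $1$ and a vertex at distance $r$ from $1$ by at most $\kappa'$. Take the filling isometric on the ball of radius $r+2\kappa'$. Then a subgroup of $\overline Q$ contained in the ball of radius $\kappa'$ lifts isomorphically to a subgroup of $Q$ contained in that ball.

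Let $u\in\overline Q$ be a non-trivial torsion element, and let $x$ be a vertex whose $\langle u\rangle$-orbit has diameter at most $\kappa$. If $x$ has depth greater than $\kappa$, then $u$ stabilizes a horoball. If not, a conjugate of $\langle u\rangle$ lifts to $Q$. In both cases $u$ has odd order.

Suppose that the centralizer of $u$ is infinite. Horoball stabilizers in $\overline Q$ are finite, so the centralizer contains some $z$ such that $d(x,zx)>2r$ and $x$, $zx$ are not in a common horoball. After conjugation, $[x,zx]$ passes through $1$. All powers of $u$ move the points of this geodesic by at most $\kappa'$, and one of these points is at distance $r$ from $1$. Lifting $\langle u\rangle$ to $Q$ contradicts the choice of $r$.
\end{proof}

\section{Randomly labelled Ramanujan graphs}

This section is devoted to the proof of the following result. Set $\theta=1/40000$.

\begin{prop}\label{key}
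There is an absolute constant $k_0\geq 3$ with the following property. Let $Q\in\mathcal C$, let $A\subseteq Q$ be admissible, and let $\{\langle c_i\rangle\}$ be a finite malnormal family of infinite cyclic subgroups. Let $R$ be sufficiently large, and let $J$ be the finite set of Leinert pairs $(F,g)$ with $F\subseteq A$, $|F|\ge k_0$ and $|g|\le R\log|F|$. Then there are non-trivial undistorted free subgroups $P_j$, $j\in J$, each with a decreasing sequence of normal subgroups $N_{j,m}$ of finite odd index and trivial intersection, such that:
\begin{enumerate}[(a)]
\item The family $\mathcal P$ consisting of the $P_j$ and the $\langle c_i\rangle$ is malnormal.
\item If $F\subseteq A$, $|F|\ge2$ and $|g|\ge100R\log|F|$, then $(F,g)$ is a Leinert pair, and $H_{F,g}$ is undistorted and meets all conjugates of the members of $\mathcal P$ trivially.
\item If $j=(F,g)\in J$, and $\pi$ is a unitary representation of $Q$ that has no non-zero invariant vector and is trivial on some $N_{j,m}$, then $\|\pi(\nu_{F,g})\|\le3|F|^{-\theta}$.
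\end{enumerate}
\end{prop}

We need Ramanujan graphs of prime power level.

\begin{thm}[Lubotzky, Phillips and Sarnak \cite{LPS}; see {\cite[\S\S7.3--7.4]{Lub}}]\label{LPS}
Let $p<q$ be primes congruent to $1$ modulo $4$. There are a connected $(p+1)$-regular graph $\Theta$, with at most $q^3$ vertices and girth at least $2\log_pq$, and a decreasing sequence of normal subgroups of $\pi_1(\Theta)$, of $q$-power index and trivial intersection, with the following property. In each of the corresponding coverings, all adjacency eigenvalues other than $p+1$ are at most $2\sqrt p$.
\end{thm}

These coverings are the Cayley graphs of the images in $PGL_2(\Z/q^m\Z)$ of the free group generated by the standard quaternions of norm $p$. The graph $\Theta$ is the case $m=1$.

\subsection{The labelling}

For $j=(F,g)\in J$, put $k_j=|F|$ and $\nu_j=\nu_{F,g}$, and consider the symmetric probability measure
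$$\mu_j=\Big(1-\frac1{k_j}\Big)\nu_j^*\nu_j+\frac1{k_j|S|}\sum_{s\in S}s.$$
For large $R$, its support lies in the ball of radius $3R\log k_j$. By \eqref{AO} we have $\|\lambda(\mu_j)\|\le5/k_j$, so the convolution powers satisfy
\begin{equation}\label{atoms}
\mu_j^{\,\ell}(x)\le(5/k_j)^\ell\qquad(x\in Q,\ \ell\ge1).
\end{equation}
We fix $k_0\ge5^{10}$ so large that there is always a prime $p_j\equiv1\pmod4$ with
$$\tfrac12k_j^{1/10000}\le p_j\le k_j^{1/10000}.$$
Once $R$ has been fixed, take a very large prime $q\equiv1\pmod 4$. Let $\Theta_j$ be the graph of Theorem \ref{LPS} for $p_j$ and $q$, and put $\ell_j=\lfloor\frac1{20}\log_{p_j}q\rfloor$. The graphs $\Theta_j$ are regarded as disjoint, and $\Theta_j$ has girth at least $40\ell_j$.

Throughout this section, \emph{bounded} means bounded in terms of $Q$, $S$, $A$ and the $c_i$ only. We write $x\approx y$ if $x$ and $y$ are at bounded distance in the Cayley graph of $Q$, which is $\delta$-hyperbolic. All paths in the graphs $\Theta_j$ are without backtracking.

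Orient the edges and label them independently, those of $\Theta_j$ according to $\mu_j$. A reversed edge has the inverse label, and $\lab(\gamma)\in Q$ is the product of the labels along a path $\gamma$. A \emph{block} is a path of length $\ell_j$ in some $\Theta_j$. There are at most $2|J|q^{3.05}$ blocks, and their labels have length $O(\log q)$ for fixed $R$. For each $x\in Q$ fix a geodesic $[1,x]$, and call its vertices the \emph{prefixes} of $x$.

For a block $\gamma$ of $\Theta_j$, let $\Pi_\gamma$ be the symmetric set consisting of:
\begin{itemize}
\item the prefixes of the labels of all blocks, in any of the graphs, that have no unoriented edge in common with $\gamma$, and their inverses;
\item the elements of length at most $\log\log q$;
\item the powers $c_i^n$ with $|n|\le q$.
\end{itemize}
For large $q$, this set contains all elements of bounded length that occur below, and $|\Pi_\gamma|\le q^4$. Let $W_\gamma$ consist of $1$ and all products
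$$u_0gu_1g^{-1}\cdots u_{n-1}g^{-1}$$
in which $n$ is even, $g\in\Pi_\gamma^{10}$, and the $u_i$ belong to $U(F)$ for some $F\subseteq A$ with $|F|\ge2$ and $|F|^n\le k_j^{\ell_j/5}$. Then $|W_\gamma|\le q^{41}k_j^{2\ell_j/5}$ for large $q$.

Finally, let $\mu_{j,t}$ be the distribution of the label of a uniformly chosen path of length $t$ in $\Theta_j$. Fix $0<\eta<1$, independent of $q$, such that
\begin{equation}\label{eta}
\frac{1+\eta}{1-\eta}\,(1+p_j^{-1/2})^2\le1+3p_j^{-1/2}\qquad(j\in J).
\end{equation}

\begin{lem}\label{generic}
For all large $q$ there is a labelling such that
\begin{gather}
\lab(\gamma)\notin\Pi_\gamma^{20}\,W_\gamma\,\Pi_\gamma^{20}\quad\text{for every block }\gamma,\label{G}\\
(1-\eta)\mu_j^{\,t}\le\mu_{j,t}\le(1+\eta)\mu_j^{\,t}\quad\text{for }j\in J\text{ and }t=1,2.\label{LLN}
\end{gather}
\end{lem}

\begin{proof}
The label of a block $\gamma$ of $\Theta_j$ has law $\mu_j^{\,\ell_j}$ and is independent of $\Pi_\gamma$ and $W_\gamma$. Also $p_j^{\ell_j}\ge q^{1/21}$ for large $q$. By \eqref{atoms}, the probability that \eqref{G} fails for $\gamma$ is at most
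$$q^{201}(5k_j^{-3/5})^{\ell_j}\le q^{201}k_j^{-\ell_j/2}\le q^{201-10000/42}\le q^{-37}.$$
So \eqref{G} holds with probability tending to $1$.

The expectation of $\mu_{j,t}$ is the finitely supported measure $\mu_j^{\,t}$. A path of length $t\le2$ shares edges with a number of other such paths that does not grow with $q$, while the size of $\Theta_j$ tends to infinity. By Chebyshev's inequality, \eqref{LLN} also holds with probability tending to $1$.
\end{proof}

Fix such a labelling. Let $P_j$ be the image of $\lab\colon\pi_1(\Theta_j)\to Q$, and let $N_{j,m}$ be the images of the subgroups given by Theorem \ref{LPS}.

\subsection{Lines}

A \emph{line} $L$ over $\Theta_j$ is a bi-infinite path $(v_t)_{t\in\Z}$ in $\Theta_j$ together with elements $x_t\in Q$ such that $x_t^{-1}x_{t+1}=\lab(v_tv_{t+1})$. The group $Q$ acts on lines by left translation of the $x_t$. Write $\ell=\ell_j$, let $\gamma_s$ be the block from $v_{s\ell}$ to $v_{(s+1)\ell}$, and put $I_s=x_{s\ell}[1,\lab(\gamma_s)]$. By the girth bound, $\gamma_r$ and $\gamma_s$ are edge-disjoint if $0<|r-s|\le10$.

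For vertices $y\in I_{s-1}$ and $y'\in I_{s+1}$, we have $\lab(\gamma_s)\in\Pi_{\gamma_s}^2\,y^{-1}y'\,\Pi_{\gamma_s}^2$. Thus \eqref{G} gives
\begin{equation}\label{far}
y^{-1}y'\notin\Pi_{\gamma_s}^{18}\,W_{\gamma_s}\,\Pi_{\gamma_s}^{18}.
\end{equation}
In particular $d(I_{s-1},I_{s+1})>2D$, where $D=\lfloor\frac12\log\log q\rfloor$. Let $y_s$ be the first vertex of $I_s$ at distance $D$ from $I_{s-1}$. It is at distance greater than $D$ from $I_{s+1}$. The quadrilateral with vertices $y_{s-1},x_{s\ell},x_{(s+1)\ell},y_{s+1}$ is $2\delta$-slim, so $y_s$ is within $2\delta$ of $[y_{s-1},y_{s+1}]$. Hence $(y_s)$ is a $2\delta$-chain. We call its endpoints the endpoints of $L$.

Fact \ref{chain} gives $d(y_r,y_s)\ge|r-s|$. Since every finite path extends to a line, $\lab\colon\pi_1(\Theta_j)\to Q$ is a quasi-isometric embedding. It is injective because $\pi_1(\Theta_j)$ is torsion-free. So $P_j$ is free and undistorted, and the $N_{j,m}$ have odd index and trivial intersection.

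Let $\Gamma$ be a geodesic line with the endpoints of $L$. Choose increasing integers $\tau_s$ with $\Gamma(\tau_s)\approx y_s$, so that $\tau_{s+1}-\tau_s\ge D/2$. Write $\Gamma(a,b)=\Gamma(a)^{-1}\Gamma(b)$.

\begin{lem}\label{read}
With this notation, the following hold.
\begin{enumerate}[(a)]
\item If a block $\gamma$ is edge-disjoint from $\gamma_r,\dots,\gamma_{r+4}$, then $\Gamma(a,b)\in\Pi_\gamma^8$ for all integers $a,b\in[\tau_r,\tau_{r+4}]$.
\item $\Gamma(\tau_{s-1},\tau_{s+1})\notin\Pi_{\gamma_s}^{17}\,W_{\gamma_s}\,\Pi_{\gamma_s}^{17}$ for every $s$.
\end{enumerate}
\end{lem}

\begin{proof}
The segment $\Gamma([\tau_s,\tau_{s+1}])$ lies in a bounded neighbourhood of $I_s\cup I_{s+1}$. So, in (a), $\Gamma(a)\approx y$ and $\Gamma(b)\approx y'$ for some vertices $y,y'$ of $I_r\cup\dots\cup I_{r+4}$. Now $y^{-1}y'$ is a product of at most six prefixes of labels of these blocks and their inverses. Part (b) follows from \eqref{far}.
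\end{proof}

For $z\in Q$, let $s_L(z)$ be the least $s$ that minimizes $d(z,y_s)$. Then $s_{hL}(hz)=s_L(z)$ for $h\in Q$. Since $D$ is large, $z\approx\Gamma(\tau)$ implies $\tau_{s-1}<\tau<\tau_{s+1}$ for $s=s_L(z)$. Let $Z_L$ be the set of vertices on geodesics joining the endpoints of $L$. It lies in a bounded neighbourhood of $\Gamma$.

\begin{lem}\label{match}
Let $L$ and $L'$ be lines with the same ordered pair of endpoints. Then they lie over the same graph, and there is $t_0\in\Z$ such that $v'_t=v_{t+t_0}$ for all $t$ and
$$|\ell s_L(z)-\ell s_{L'}(z)-t_0|\le7\ell\qquad(z\in Z_L).$$
\end{lem}

\begin{proof}
Use the same $\Gamma$ for both lines. Call $(s,r)$ \emph{matched} if the real intervals $(\tau_{s-1},\tau_{s+1})$ and $(\tau'_{r-1},\tau'_{r+1})$ meet. For a matched pair, assume by symmetry that $\tau_{s+3}\le\tau'_{r+3}$. Then $\tau_{s+1}$ and $\tau_{s+3}$ lie in $[\tau'_{r-1},\tau'_{r+3}]$. By Lemma \ref{read}, the block $\gamma_{s+2}$ shares an edge with one of $\gamma'_{r-1},\dots,\gamma'_{r+3}$. Hence the graphs coincide, and $d(v_{s\ell},v'_{r\ell})\le7\ell$.

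Lift both paths to the universal covering tree so that this inequality holds there for one matched pair. Any two matched pairs are joined by a sequence of matched pairs in which each step changes one index by one. After one step, the distance in the tree is at most $8\ell$. By the girth bound it equals the distance in the graph, so it is again at most $7\ell$. Thus the inequality holds in the tree for all matched pairs. It follows that the lifted paths coincide up to a shift $t_0$, and that $|\ell s-\ell r-t_0|\le7\ell$ for all matched pairs. Finally, $(s_L(z),s_{L'}(z))$ is matched for every $z\in Z_L$.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{key}(a)}]
The labels define a $P_j$-equivariant map from the vertices of the universal covering tree of $\Theta_j$ to $Q$. Through this map, the axis of a non-trivial $h\in P_j$ gives a line $L$ whose endpoints are $h^{-\infty}$ and $h^{+\infty}$. Let $E$ be the subgroup of $Q$ that fixes both endpoints. It is infinite cyclic. We first show that $E\subseteq P_j$.

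The periods of the path $(v_t)$ form a group $\Lambda\Z$ with $\Lambda\ge40\ell$, and some $h_0\in P_j\cap E$ shifts $L$ by $\Lambda$. For $e\in E$, Lemma \ref{match} applied to $L$ and $eL$ gives a unique $t(e)\in\Lambda\Z$ with
$$|\ell s_L(ez)-\ell s_L(z)-t(e)|\le7\ell\qquad(z\in Z_L).$$
Then $|t(ee')-t(e)-t(e')|\le21\ell<\Lambda$, so $t\colon E\to\Lambda\Z$ is a homomorphism. Since $h_0^\ell y_s=y_{s+\Lambda}$, we have $t(h_0^\ell)=\ell\Lambda$, that is, $t(h_0)=\Lambda$. Therefore $h_0$ generates $E$.

Now suppose that $h=yh'y^{-1}$ with $h'\in P_{j'}$, and let $L'$ be the line of $h'$. By Lemma \ref{match} applied to $L$ and $yL'$, we have $j=j'$, and the two axes project to the same path up to a shift. So $L'$ is a shift of $bL$ for some $b\in P_j$. Then $yb\in E\subseteq P_j$, whence $y\in P_j$.

Finally, suppose that $h\in y\langle c_i\rangle y^{-1}$. Then $\Gamma$ lies in a bounded neighbourhood of $y\langle c_i\rangle$. Up to bounded factors on both sides, $\Gamma(\tau_{-1},\tau_1)$ is thus a power $c_i^n$ with $|n|=O(\log q)$. So it belongs to $\Pi_{\gamma_0}^3$, contrary to Lemma \ref{read}(b).
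\end{proof}

The proof of part (b) rests on the fact that an $(F,g)$-sequence retraces the same element $g$ again and again, while by Lemma \ref{read} a line cannot repeat itself.

\begin{proof}[\textbf{Proof of Proposition \ref{key}(b)}]
As $R$ is large, Lemma \ref{pingpong} shows that $(F,g)$ is a Leinert pair and that $H_{F,g}$ is undistorted. It remains to show that an $(F,g)$-sequence $(z_i)$ cannot have the endpoints of a coset $y\langle c\rangle$, where $c$ is one of the $c_i$, or those of a line.

Let $\Gamma$ be a geodesic with the endpoints of $(z_i)$. By Lemma \ref{pingpong} and Fact \ref{chain}, there are increasing integers $\sigma_i$ with $\Gamma(\sigma_i)\approx z_i$. The numbers $\sigma_{i+1}-\sigma_i$ differ from $|g|$ by a bounded amount, so they are at least $|g|/2$. Let $g(t)$ be the prefix of $g$ of length $t$, with $g(t)=g$ for $t>|g|$. For even $i$ we have $z_{i+1}=z_iu_ig$ and $z_{i-1}\approx z_ig$. Geodesics with close ends fellow travel, so for even $i$
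\begin{equation}\label{reflect}
\begin{aligned}
\Gamma(\sigma_i+t)&\approx z_iu_ig(t)&&(0\le t\le\sigma_{i+1}-\sigma_i),\\
\Gamma(\sigma_i-t)&\approx z_ig(t)&&(0\le t\le\sigma_i-\sigma_{i-1}).
\end{aligned}
\end{equation}

Suppose first that $\Gamma$ has the endpoints of $y\langle c\rangle$. Put $h_1=z_0^{-1}y$ and $h_2=u_0^{-1}h_1$. By \eqref{reflect}, for each prefix $x$ of $g$ there are $b_1,b_2$ of bounded length with $xb_1\in h_1\langle c\rangle$ and $xb_2\in h_2\langle c\rangle$. Since $R$ is large, two distinct prefixes $x,x'$ share the same pair $(b_1,b_2)$. Then $x'x^{-1}$ belongs to both $h_1\langle c\rangle h_1^{-1}$ and $h_2\langle c\rangle h_2^{-1}$. Malnormality gives $h_1^{-1}u_0h_1\in\langle c\rangle$. This is impossible, because $u_0$ is a non-trivial torsion element.

Suppose now that $\Gamma$ has the endpoints of a line over $\Theta_j$, and choose $s$ with $\tau_s\le\sigma_0<\tau_{s+1}$.

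\smallskip
\emph{Case 1: $\sigma_{-1}\le\tau_{s-2}$ and $\tau_{s+3}\le\sigma_1$.} By \eqref{reflect}, the elements $\Gamma(\sigma_0+a,\sigma_0+b)$ and $\Gamma(\sigma_0-a,\sigma_0-b)$ agree up to bounded factors on both sides whenever
$$0\le a,b\le\min\{\tau_{s+3}-\sigma_0,\ \sigma_0-\tau_{s-2}\}.$$
If the first number is the minimum, the reflection about $\sigma_0$ sends $\tau_{s+1}$ and $\tau_{s+3}$ into $[\tau_{s-3},\tau_{s+1}]$. Lemma \ref{read}(a) then gives $\Gamma(\tau_{s+1},\tau_{s+3})\in\Pi_{\gamma_{s+2}}^{10}$. Otherwise, the reflection sends $\tau_{s-2}$ and $\tau_s$ into $[\tau_s,\tau_{s+4}]$, and $\Gamma(\tau_{s-2},\tau_s)\in\Pi_{\gamma_{s-1}}^{10}$. Both conclusions contradict Lemma \ref{read}(b).

\smallskip
\emph{Case 2: $[\sigma_{-1},\sigma_0]\subseteq[\tau_{s-2},\tau_{s+1}]$ or $[\sigma_0,\sigma_1]\subseteq[\tau_s,\tau_{s+3}]$.} Put $\gamma=\gamma_{s+5}$. By \eqref{reflect} and Lemma \ref{read}(a), all prefixes of $g$, including $g$ itself, belong to $\Pi_\gamma^{10}$. Using \eqref{reflect} again, $\Gamma(\tau)\in z_i\Pi_\gamma^{12}$ whenever $i$ is even and $\sigma_{i-1}\le\tau<\sigma_{i+1}$. Let $i$ and $i+n$ be the even indices that correspond in this way to $\tau_{s+4}$ and $\tau_{s+6}$. Then
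\begin{equation}\label{lowentropy}
\Gamma(\tau_{s+4},\tau_{s+6})\in\Pi_\gamma^{12}\,z_i^{-1}z_{i+n}\,\Pi_\gamma^{12}.
\end{equation}
The label of a block of $\Theta_j$ has length at most $3R\ell\log k_j$. Hence, with $O(1)$ denoting bounded quantities,
$$(n-2)\,|g|/2\le\tau_{s+6}-\tau_{s+4}\le9R\ell\log k_j+O(1).$$
Since $|g|\ge100R\log|F|$ and $q$ is large, this yields
$$n\log|F|\le\tfrac{18}{100}\,\ell\log k_j+O(1)\le\tfrac15\,\ell\log k_j.$$
So $z_i^{-1}z_{i+n}\in W_\gamma$, and \eqref{lowentropy} contradicts Lemma \ref{read}(b).

None of the conditions imposed on $q$ depends on $F$ or $g$, so the proof is complete.
\end{proof}

\subsection{The spectral estimate}

\begin{proof}[\textbf{Proof of Proposition \ref{key}(c)}]
We drop the index $j$. Lift the labelling to the finite covering $\Theta'$ of $\Theta$ that corresponds to $N_m$, and fix a vector $\xi$. Since $\pi$ is trivial on $N_m$, we may define $f(v)=\pi(\lab(\beta))\xi$, where $\beta$ is any path in $\Theta'$ from the base vertex to $v$. If $\gamma$ is a path from $v$ to $v'$, then $\|f(v)-f(v')\|=\|\xi-\pi(\lab(\gamma))\xi\|$. So the mean of $\|f(v)-f(v')\|^2$ over the paths of length $t$ in $\Theta'$ is
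$$\mathcal E_t=\sum_{x\in Q}\mu_t(x)\,\|\xi-\pi(x)\xi\|^2,$$
where $\mu_t=\mu_{j,t}$ is the empirical distribution in \eqref{LLN}.

Let $M$ be the adjacency operator of $\Theta'$ and let $d=p+1$. The paths of length two are counted by $M^2-d$. With the uniform probability on the vertices, we get
$$\mathcal E_1=\frac2d\,\langle(d-M)f,f\rangle,\qquad \mathcal E_2=\frac2{dp}\,\langle(d+M)(d-M)f,f\rangle.$$
By Theorem \ref{LPS}, $\mathcal E_2\le p^{-1}(d+2\sqrt p)\,\mathcal E_1=(1+p^{-1/2})^2\mathcal E_1$.

Let $T=\pi(\mu)$, a self-adjoint contraction. As $\xi$ was arbitrary, \eqref{LLN} and \eqref{eta} give $1-T^2\le(1+3p^{-1/2})(1-T)$, that is,
$$(1-T)(3p^{-1/2}-T)\ge0.$$
Hence the spectrum of $T$ lies in $[-1,3p^{-1/2}]\cup\{1\}$. If it contained $1$, this isolated point would be an eigenvalue. An eigenvector would be fixed by the support of $\mu$, which contains $S$, and this is excluded. So $T\le3p^{-1/2}$, and
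$$(1-1/k)\,\|\pi(\nu)\|^2\le3p^{-1/2}+1/k\le(3\sqrt2+1)\,k^{-2\theta}.$$
It follows that $\|\pi(\nu)\|\le3k^{-\theta}$.
\end{proof}

\section{A group without infinite interpolation sets}

We first combine the two preceding sections into one inductive step.

\begin{prop}\label{step}
Let $Q\in\mathcal C$, let $A\subseteq Q$ be admissible and let $B\subseteq Q$ be finite. For every sufficiently large $R$, there is a quotient $\overline Q\in\mathcal C$ of $Q$ such that:
\begin{enumerate}[(a)]
\item The quotient map is injective on $A\cup B$ and sends the elements of $B$ to elements of finite order.
\item If $(F,g)$ is a Leinert pair in $Q$ with $F\subseteq A$, $|F|\ge k_0$ and $|g|\le R\log|F|$, then $\|\pi(\nu_{F,g})\|\le3|F|^{-\theta}$ for every unitary representation $\pi$ of $\overline Q$ without non-zero invariant vectors.
\item If $F\subseteq A$, $|F|\ge2$, and $\overline g\in\overline Q$ satisfies $|\overline g|\ge100R\log|F|$, then $(\overline F,\overline g)$ is a Leinert pair in $\overline Q$.
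\end{enumerate}
\end{prop}

\begin{proof}
We may assume that $B$ contains an element of infinite order. Let the $\langle c_i\rangle$ represent the conjugacy classes of the maximal cyclic subgroups containing such elements of $B$. Apply Proposition \ref{key}. The members of $\mathcal P$ are torsion-free. They are proper, since $Q$ is not cyclic and has torsion when $J\ne\emptyset$.

Let $\overline Q$ be the filling along the subgroups $N_{j,m}$ and $\langle c_i^{3^m}\rangle$, where $m$ is large. Then $\overline Q\in\mathcal C$ by Lemma \ref{stay}. Part (a) follows from Theorem \ref{filling}(b) and the choice of the $c_i$, and part (b) follows from Proposition \ref{key}(c).

Let $\Sigma$ be the finite set of Lemma \ref{stay}, which does not depend on $m$. That lemma gives (c) for $\overline g\notin\overline\Sigma$. If $\overline g$ is the image of $g\in\Sigma$, then $|g|\ge|\overline g|\ge100R\log|F|$. By Proposition \ref{key}(b) and Theorem \ref{filling}(c), $(F,g)$ is a Leinert pair and $H_{F,g}$ injects into $\overline Q$ for large $m$. Only finitely many pairs $(F,g)$ arise in this way, so one $m$ serves for all of them.
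\end{proof}

There is a gap between the ranges of lengths in (b) and (c). It will be bridged by passing to subsets of $F$.

\begin{proof}[\textbf{Proof of Theorem \ref{B}}]
The given group $Q_0$ belongs to $\mathcal C$. Suppose that $Q_i\in\mathcal C$ has been defined and that its ball $A_i$ of radius $i$ is admissible, which is trivially true for $i=0$. Let $B_i$ be its ball of radius $2i+2$. Let $Q_{i+1}$ be given by Proposition \ref{step} for $A_i$, $B_i$ and a number $R_i$. We choose the $R_i$ increasing to infinity and, by Lemma \ref{pingpong}, so large that
\begin{equation}\label{long}
(F,g)\text{ is a Leinert pair in }Q_i\text{ if }F\subseteq A_i,\ |F|\ge2\text{ and }|g|>R_i.
\end{equation}
By Proposition \ref{step}(a), $A_{i+1}$ is admissible, so the induction continues. Let $G$ be the direct limit of the $Q_i$. Each $B_i$ injects into $G$, so $G$ is infinite.

Let $F\subseteq G$ have $k$ elements, and put $k'=\lfloor k^{1/100}\rfloor$. By taking $C$ large, we may assume that $k'\ge k_0$. Then $k'\ge k^{1/200}$. Choose $i_0$ such that $F$ lifts to $A_{i_0}$, and regard $F$ as a subset of $A_i$ for all $i\ge i_0$. All but finitely many $g\in G$ have length $n\ge100R_{i_0}\log k'$. Fix such a $g$. A shortest word for it defines an element of length $n$ in every $Q_i$, which we also denote by $g$. There is $i>i_0$ with
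$$100R_{i-1}\log k'\le n<100R_i\log k'\le R_i\log k.$$
Let $\pi$ be a unitary representation of $G$ without non-zero invariant vectors, regarded as a representation of $Q_{i+1}$.

If $n>R_i$, then $(F,g)$ is a Leinert pair in $Q_i$ by \eqref{long}. Proposition \ref{step}(b) gives $\|\pi(\nu_{F,g})\|\le3k^{-\theta}$.

If $n\le R_i$, consider any $F'\subseteq F$ with $k'$ elements. By Proposition \ref{step}(c) at step $i-1$, the pair $(F',g)$ is a Leinert pair in $Q_i$. Since $n\le R_i\log k'$, Proposition \ref{step}(b) at step $i$ gives $\|\pi(\nu_{F',g})\|\le3(k')^{-\theta}$. The measure $\nu_{F,g}$ is the average of these $\nu_{F',g}$, so it satisfies the same bound.

In both cases \eqref{powers} holds with $\alpha=\theta/200$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{C}}]
Let $G$ be the group just constructed, starting from the free group of rank two. Let $\pi$ be a unitary representation of $G$ without non-zero invariant vectors. Let $\mathcal L$ be the set of cluster points of $\pi(g)$, as $g\to\infty$, in the weak operator topology. It is closed, and it is stable under adjoints and under left multiplication by $\pi(G)$. By separate continuity of the product, it is a semigroup.

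Let $T\in\mathcal L$, so that $T^*T\in\mathcal L$. Closed balls are weakly closed, so \eqref{powers} remains true with $T^*T$ in place of $\pi(g)$. Hence, for every finite $F\subseteq G$ and every vector $\xi$,
$$\frac1{|F|}\sum_{a\in F}\|T\pi(a)^{-1}\xi\|^2\le C|F|^{-\alpha}\|\xi\|^2.$$
This forces $\|T\pi(a)^{-1}\xi\|\to0$ as $a\to\infty$. Therefore $TT'=0$ for all $T'\in\mathcal L$, and taking $T'=T^*$ gives $T=0$. By compactness, $\pi(g)\to0$ weakly as $g\to\infty$. This is the Howe--Moore property.

Splitting off the invariant vectors of an arbitrary representation, we obtain $B(G)\subseteq\C1+c_0(G)$. So $eG$ and $\w G$ are quotients of the one-point compactification $G\cup\{\infty\}$. The irreducible representations separate the points of $G$. A non-trivial one also separates each of them from $\infty$, where it takes the value $0$. Thus $\w G=eG=G\cup\{\infty\}$, and the assertions on sequences and interpolation sets follow.

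It remains to prove that $G$ is simple. By the Howe--Moore property, no non-trivial irreducible representation has an infinite kernel. So every proper normal subgroup $N$ is finite. The centralizer of $N$ is then a normal subgroup of finite index, hence equal to $G$. Since $G$ is finitely generated, an element of $N$ is the image of a central element of some $Q_i$. Groups in $\mathcal C$ have trivial centre, so $N$ is trivial.
\end{proof}

The construction uses infinitely many relations and produces only countable groups. This leaves the following questions open.

\begin{prob}
Does every infinite finitely presented group contain an infinite $I_0$ set? Does every uncountable discrete group contain one?
\end{prob}

\end{document}
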